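# Compactness of self-dual Einstein fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider complete self-dual Einstein 4-manifolds that are asymptotically real or complex hyperbolic. We show that such metrics cannot degenerate unless their conformal infinity does: if the boundary structures converge and the Euler characteristics are bounded, then a subsequence converges smoothly. No smallness, symmetry, positivity or non-collapsing assumption is made. Consequently, bounding a self-dual Einstein metric on a given manifold is a closed condition on conformal and CR structures, and it propagates along real analytic families.

A complete Einstein 4-manifold modelled at infinity on real or complex hyperbolic space induces a conformal or a CR structure on its boundary. We call the manifold a *filling* of that structure; precise definitions are in §2.1. Only special boundary structures have a filling that is also self-dual, $W^-=0$.

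Near the round 3-sphere these structures are understood. In the conformal case their description is LeBrun's positive frequency conjecture [Le], proved by Biquard [Bi2]. In the CR case, Biquard [Bi3] showed that they form a submanifold transverse to the boundaries of Kähler–Einstein metrics. Both results come from the implicit function theorem. Far from the round sphere there are explicit examples with symmetries, such as those of Hitchin [Hi] and Calderbank–Singer [CS].

The basic global question is what happens to a self-dual Einstein metric under a large deformation. Curvature might concentrate, a cusp might form, or a region might collapse, while the boundary structure stays perfectly smooth. We prove that none of this occurs.

**Theorem.** *Let $Y$ be a closed 3-manifold. Let $c_i$ be conformal structures, or strictly pseudoconvex CR structures, on $Y$, converging smoothly to a structure $c$ of the same kind. Let $(M_i,g_i)$ be self-dual Einstein fillings of $c_i$, with $\chi(M_i)$ bounded above.*

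*Then $c$ has a self-dual Einstein filling $(M,g)$ and, along a subsequence, there are diffeomorphisms $F_i:M\to M_i$, inducing the identity on $Y$, such that $F_i^*g_i\to g$ uniformly on $M$ with all derivatives.*

In the CR case, Gray's theorem has been used to fix the contact structure.

**Corollary.**

1. *The structures with a self-dual Einstein filling on a given manifold $M$ form a closed set. Each structure has only finitely many self-dual Einstein fillings with Euler characteristic below a given bound.*
2. *Let $(c_t)_{t\in T}$ be a real analytic family, with $T$ connected. The parameters for which $c_t$ has a self-dual Einstein filling on $M$ form a closed analytic subset of $T$. In particular, if this set has an interior point, then every $c_t$ has such a filling.*
3. *Any self-dual Einstein filling, of any topology, of a structure close enough to the standard one on $S^3$ is a small deformation of the symmetric metric on the ball.*

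By the last statement, the local families of [Bi2, Bi3] account for all self-dual Einstein fillings of nearly standard spheres.

Anderson [An1] studied limits of asymptotically real hyperbolic Einstein metrics and singled out orbifold points and cusps as the obstacles to compactness. The compactness theorems of Chang–Ge–Qing [CGQ], and the recent work [Lo, MWYZ], concern conformal infinities of nonnegative Yamabe type and use restrictions on the topology. In the self-dual case, Fine [Fi2] excluded bubbles in the absence of collapse. The main task here is to exclude collapse, with no curvature bound available. The theorem also separates the two families compared in [Bi3]: the Kähler–Einstein domains $\{z_1^2+z_2^2+z_3^2=t,\ |z|<1\}$ become singular as $t\to0$, although their boundaries converge.

The theorem does not give an intrinsic test for fillability. Nor does it treat cone singularities, which enter the approach suggested in [Fi2] to the problem of closed non-symmetric examples.

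The proof has three steps. First, a rigidity statement outside a horoball shows that the fillings have collars of uniform size. The remaining compact part then has bounded volume and bounded $L^2$ curvature.

Second, if its diameter tends to infinity, we examine it from a point chosen at random in a net, counting points rather than volume. The limit is collapsed and carries local Killing fields. When there are only one or two of them, self-duality produces a canonical vector field of positive divergence on the orbit space, and the mass transport principle forbids this. So there must be a long thin neck.

Third, the volume form of a self-dual Einstein metric is a Pontryagin form. The Chern–Simons invariant of a cross-section of the neck therefore measures enclosed volume. It turns out to be at least a fixed multiple of the area of the cross-section. This prevents the neck from closing up or turning around, even at points of unbounded curvature, so the neck can never end.

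Section 1 contains the local computations with Killing fields. Section 2 treats infinity. The theorem and the corollary are proved in Section 3.

## 1. Killing fields

Throughout, $\operatorname{Ric}=-3g$ and $\Delta=\operatorname{div}\nabla$. The moment map below is that of Galicki–Lawson [GL]. The three geometries of this section were described by Tod [To], Calderbank–Pedersen [CP] and Cortés–Murcia [CM]. We derive directly the identities that we need.

### 1.1. The moment map

View $E=\Lambda^-$ as a Euclidean bundle of skew endomorphisms whose unit vectors are complex structures. An oriented orthonormal frame is a quaternionic triple $I_1,I_2,I_3$. Put $\omega(X,X')=\sum_a\langle I_aX,X'\rangle I_a$. The self-dual Einstein equation says that the curvature of $E$ is
$$R(X,X')u=\omega(X,X')\times u. \tag{1.1}$$
In particular its Pontryagin form is $\sum\omega_a\wedge\omega_a=6\,\mathrm{vol}$, for the orientation defined by the $I_a$; see [Fi1].

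For a Killing field $K$, let $\frac12\mu_K$ be the $E$-component of $\nabla K$. The identities $\nabla_X\nabla K=R(X,K)$ and $\mathcal L_Ku=\nabla_Ku-\mu_K\times u$ give
$$\nabla_X\mu_K=\omega(X,K),\qquad \mu_{[K,L]}=\omega(K,L)-\mu_K\times\mu_L. \tag{1.2}$$

### 1.2. One Killing field

**Lemma 1.1.** *Let $K$ be a Killing field without zeros, and let $z=1/|\mu_K|$. Then $z$ is superharmonic, and $-\Delta z\geq2z$ as distributions. On the local orbit space, the vector field $V=-|K|\nabla z$ depends only on the line $\mathbb RK$, and*
$$\operatorname{div}V\geq2|K|z,\qquad |V|=|\nabla\log z|^2.$$

*Proof.* By (1.2), $\Delta\mu_K=2\mu_K$, $|\nabla\mu_K|^2=3|K|^2$ and $|\nabla|\mu_K||=|K|$. Hence $\Delta z=-2z$ where $\mu_K\ne0$. Since $\nabla\mu_K$ has rank three, $\mu_K$ vanishes at most along curves. There $z$ tends to $+\infty$, so it extends superharmonically. Finally, on invariant functions $\Delta=|K|^{-1}\operatorname{div}(|K|\nabla\,\cdot)$, with the divergence taken on the orbit space. ∎

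### 1.3. Two commuting Killing fields

Let $K_1,K_2$ commute and have no common zero. Put $A=|K_1\wedge K_2|$. The local orbit space is a surface with boundary $\{A=0\}$. Indeed, where $A=0$ one combination of the fields vanishes along a surface, and $A$ is a positive smooth multiple of the distance to that surface.

**Lemma 1.2.** *The orbit space carries a vector field $V$, depending only on the span of $K_1,K_2$, such that*
$$\operatorname{div}V\geq f+\tfrac16|V|^2$$
*for a function $f$ that is positive almost everywhere. This field vanishes on the boundary. It is smooth except at isolated points, where $|V|=O(\mathrm{dist}^{-2/3})$.*

*Proof.* Work where $A>0$, and write $\mu_j=\mu_{K_j}$. By (1.2), $\mu_1\times\mu_2=\omega(K_1,K_2)=AI$, where $I$ is a unit section for which the orbits are complex curves.

The $I$-component of $\mu_j$ vanishes, and so does the restriction of $dK_j^\flat$ to the orbits. Hence $dK_j^\flat$ vanishes on their orthogonal complement, which is therefore integrable. We compute on a leaf, with complex structure $I$ and Gauss curvature $\kappa$.

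Differentiating $\langle\mu_j,I\rangle=0$ shows that $I$ is parallel along the leaf. Thus $L=I^\perp\subset E$ is a Hermitian line bundle with connection. The forms $\nabla\mu_j=\omega(\cdot,K_j)$ are complex linear, so the $\mu_j$ are holomorphic. By (1.1), a local holomorphic section of $L$ satisfies $\Delta\log|\cdot|=1$ away from its zeros.

In unit frames, write $k_j$ for the complex derivative of $\mu_j$. Then $A=\operatorname{Im}(\bar\mu_1\mu_2)=\operatorname{Im}(\bar k_1k_2)$. The Wronskian $\psi=\mu_1k_2-\mu_2k_1$ is a holomorphic 1-form with values in $L^2$. We obtain
$$\Delta A=6A,\qquad |\nabla A|^2=|\bar\mu_1k_2-\bar\mu_2k_1|^2=|\psi|^2+4A^2,$$
and $\Delta\log|\psi|=\kappa+2$ where $\psi\neq0$.

If $\psi\equiv0$, take $V=\nabla\log A$. It has norm $2$ and divergence $2$, and $A$ has no zeros.

Otherwise put
$$u=\log\frac{|\psi|}{|\nabla A|}\leq0,\qquad Z=\frac{6A\nabla A}{|\nabla A|^2},\qquad U=\nabla u+Z.$$
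On any surface, $\Delta\log|\nabla A|=\kappa+\operatorname{div}(\Delta A\,\nabla A/|\nabla A|^2)$. Therefore $\operatorname{div}U=2$. Since $|Z|\leq3$, we have $\langle\nabla u,U\rangle\geq(|U|^2-9)/2$. So $V=e^{u/3}U$ satisfies
$$\operatorname{div}V\geq e^{u/3}\left(\tfrac12+\tfrac16|U|^2\right)\geq\tfrac12e^{u/3}+\tfrac16|V|^2.$$
The estimate at the zeros of $\psi$ follows from holomorphicity. The formula $e^{2u}=1-4A^2/|\nabla A|^2$ shows that $V=O(A)$ at the boundary. ∎

### 1.4. Three Killing fields

Let a three-dimensional nilpotent algebra of Killing fields act with hypersurface orbits. Let $n=\partial_r$ be a unit normal and $\mathbb I=\nabla n$ the shape operator. Identify $E$ with $n^\perp$ by $u\mapsto un$. Then $\omega(n,K)=K$ and $\omega(K,L)=K\times L$. At each point we can write
$$\mu_K=SK,\qquad [K,L]=-2x\,\langle K\times L,e\rangle\,e,$$
where $S$ is an endomorphism, $x$ is a number, and $e$ is a unit vector in a central direction. We use orthonormal bases with third vector $e$. Koszul's formula gives
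$$S=\mathbb I+\operatorname{diag}(x,x,-x), \tag{1.3}$$
and the second equation of (1.2) becomes
$$\operatorname{cof}S-2x\,See^T=1. \tag{1.4}$$
For an invariant metric that is not self-dual Einstein, (1.3) still holds, and the left side of (1.4) is the curvature of $E$ along the orbit.

**Lemma 1.3.** *Put $s=\det S$. Then $s\ne0$, and the following hold.*

1. *$S=\operatorname{diag}(s,s,1/s)$ and $2x=s^3-s$. If $s\geq1$, this is a nondegenerate solution of (1.4) for fixed $x$.*
2. *$\partial_rs=\frac12(s^2-1)(s^2-2)$.*
3. *In an invariant trivialization of $E$, the Chern–Simons primitive of $6\,\mathrm{vol}$ restricts on each orbit to $s+1/s$ times the volume form of the orbit.*

*If $s$ is positive and defined for all $r\in\mathbb R$, then $1\leq s\leq\sqrt2$ and $\mathbb I\geq1/\sqrt2$.*

*Proof.* Multiplying (1.4) by $S^T$ gives $s\cdot1=S^T+2xS^TSee^T$. So $S^T=s$ on $e^\perp$. If $s=0$, then $S$ has rank at most one, which contradicts (1.4). Hence $Se=e/s$ and $se=(1+2x/s)S^Te$. This gives the form of $S$ and the value of $x$.

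In the linearization of (1.4), the off-diagonal equations force the off-diagonal entries of $\dot S$ to vanish. The diagonal equations give $\dot S_{11}=\dot S_{22}=-s^2\dot S_{33}$ and $(3s^3-s)\dot S_{33}=0$. This proves (1).

Along a normal geodesic, $\nabla_n\mu_K=S^{-1}\mu_K$. Applying this to a central field shows that $e$ is parallel. A field $K$ initially orthogonal to $e$ stays so and equals $\mu_K/s$. Thus $\mathbb IK=\nabla_nK=s^{-1}(1-\partial_rs)K$. Comparison with (1.3) gives (2).

In an invariant trivialization, the connection form along the orbit is $S$ and its curvature is the identity. The Chern–Simons density is therefore $\operatorname{tr}S-\det S=s+1/s$.

Finally, a solution of (2) with $0<s<1$ reaches zero in finite backward time, and one with $s>\sqrt2$ blows up in finite forward time. The bound on $\mathbb I$ follows from (1.3). ∎

## 2. Behaviour at infinity

### 2.1. Fillings

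Let $(H,g_0)$ be real or complex hyperbolic space of real dimension four. Write $H=\mathbb R_b\times N$, where $N$ is $\mathbb R^3$ or the Heisenberg group. There are left invariant fields $X_j$ on $N$, with $X_3$ central, such that $e_0=\partial_b$ and $e_j=e^{-\lambda_jb}X_j$ are orthonormal. Here $(\lambda_j)$ is $(1,1,1)$ or $(1/\sqrt2,1/\sqrt2,\sqrt2)$. These are the solutions $s=1$ and $s=\sqrt2$ of Lemma 1.3. Put $\mathcal H=\sum\lambda_j>2$.

A metric $\gamma$ in a conformal class, or a CR structure $J$ with contact form $\eta$, defines on $Y_R=[R,\infty)\times Y$ the model metric
$$\hat g=dr^2+e^{2r}\gamma\qquad\text{or}\qquad \hat g=dr^2+e^{\sqrt2r}d\eta(\cdot,J\cdot)+2e^{2\sqrt2r}\eta^2.$$
Let $C_\delta$ denote the tensors all of whose covariant derivatives are $O(e^{-\delta r})$. On $H$ we use $b$ in place of $r$. We have $\operatorname{Ric}\hat g+3\hat g\in C_{1/2}$. Based at points with $r=R\to\infty$, the pair $(\hat g,r-R)$ converges to $(g_0,b)$.

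A *filling* is a connected, oriented, complete manifold $(M,g)$, with a diffeomorphism $\Phi$ from some $Y_R$ onto the complement of a relatively compact open set, such that $\Phi^*g-\hat g\in C_\delta$ for some $\delta>0$. A *collar* is an embedding of some $Y_R$ that equals $\Phi\circ\exp\xi$ for large $r$, with $\xi\in C_{\delta'}$ for some $\delta'>0$. A diffeomorphism *induces the identity on $Y$* if it takes collars to collars. Fillings related by such an isometry are identified.

For the structures $c_i$ of the theorem we choose models with $\hat g_i\to\hat g$ uniformly with all derivatives.

We use three known facts about the gauged Einstein operator $P=\nabla^*\nabla-2\mathring R$. For the first two and the deformation theorem, see [Bi1, Chapter I] and, in the real case, [Lee].

* **(A)** On $H$, the Green kernel of $P$ is $O(e^{-\sigma\,\mathrm{dist}})$ at large distance, for every $\sigma<\mathcal H$.
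* **(B)** On any filling, $P:C^{2,\alpha}_\delta\to C^\alpha_\delta$ is Fredholm of index zero for $0<\delta<\mathcal H$. Its kernel and cokernel are given by its $L^2$ kernel.
* **(C)** For a self-dual Einstein filling, the $L^2$ kernel vanishes by a Weitzenböck formula [BR]. Every nearby boundary structure then has a nearby Einstein filling, given by the implicit function theorem. It is locally unique in the weighted topology, up to diffeomorphism.

### 2.2. A gauge with uniform decay

Until the end of §2.4 we work with one component of $Y$.

**Lemma 2.1.** *There are $\varepsilon>0$, $R_1$ and constants $C_k$, independent of large $i$, with the following property. Let $R\geq R_1$, and suppose that $M_i$ has a collar $\Phi$ on $Y_R$ with $\|\Phi^*g_i-\hat g_i\|_{C^4}\leq\varepsilon$. Then it has a collar $\Psi$ on $Y_{R+3}$, in harmonic gauge with respect to $\hat g_i$, such that*
$$|\nabla^k(\Psi^*g_i-\hat g_i)|\leq C_ke^{-(r-R)/4}. \tag{2.1}$$

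*Proof.* Cut off $\Phi^*g_i$ to a metric $g'$ that equals $\hat g_i$ near $r=R$ and is unchanged for $r\geq R+1$. We seek a harmonic map $\exp\xi:(Y_R,g')\to(Y_R,\hat g_i)$ with $\xi=0$ on the boundary.

The linearized operator is $\nabla^*\nabla-\operatorname{Ric}$, and $-\operatorname{Ric}\geq2$. By the maximum principle it is uniformly invertible on Hölder spaces, both without weight and with any small positive weight. The contraction principle, applied in both norms, gives a solution with $\|\xi\|_{C^{4,\alpha}}\leq C\varepsilon$ and $\xi\in C_{\delta'}$ for some $\delta'>0$.

Put $\Psi=\Phi\circ(\exp\xi)^{-1}$. On $Y_{R+2}$, the tensor $h=\Psi^*g_i-\hat g_i$ has size $O(\varepsilon)$ and satisfies the elliptic equation
$$Ph=q(h)+O(e^{-r/2}), \tag{2.2}$$
where $q$ is at least quadratic in $h,\nabla h,\nabla^2h$. By (B), the decay rate of $h$ can be doubled repeatedly until $h\in C_{1/4}$.

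Apply (B) also to a fixed complete extension of $\hat g$. Its kernel is detected on a compact set. Therefore $\|k\|_{C^{2,\alpha}_{1/4}}\leq C\|Pk\|_{C^\alpha_{1/4}}$ for $k$ supported in $Y_{R_1}$, if $R_1$ is large. This estimate persists for $\hat g_i$. Use it on a cutoff of $h$, with the weight normalized as $e^{(r-R)/4}$. For small $\varepsilon$ the quadratic term is absorbed, and the other terms are bounded. Elliptic regularity gives (2.1). ∎

The construction of $\xi$ works equally well on $\{b\geq R\}\subset H$, with $g_0$ as the model.

### 2.3. Rigidity outside a horoball

The next argument combines commutation with boundary derivatives, as in [Bi3, BH], with unique continuation in the manner of Mazzeo [Ma].

**Proposition 2.2.** *Let $g=g_0+h$ be self-dual Einstein on $\{b\geq0\}$, in harmonic gauge with respect to $g_0$, with $h\in C_\delta$ for some $\delta>0$. Then there is a local isometry $D$ from $(\{b\geq0\},g)$ to $H$ that differs from the identity by $O(e^{-2b})$, with all derivatives. The constants depend only on $\delta$ and the bounds on $h$.*

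*Proof. Step 1: improving the decay.* Let $0<\sigma<\mathcal H$. The function $e^{-\sigma b}$ is an eigenfunction of $\Delta$ with eigenvalue $\sigma(\sigma-\mathcal H)<0$, so its spherical means decay exponentially. By (A), Green's representation formula is therefore valid on $C_\sigma$, and the Green operator preserves $C_\sigma$. It follows that
$$k\in C_{\sigma'},\quad Pk\in C_\sigma,\quad 0<\sigma,\sigma'<\mathcal H\quad\Longrightarrow\quad k\in C_\sigma. \tag{2.3}$$
Cut off $h$ so that it vanishes for $b\leq0$. It satisfies $Ph=q(h)$ up to a term supported in $\{0\leq b\leq1\}$ with bounded derivatives. Iterating (2.3) gives $h\in C_2$.

*Step 2: tangential derivatives.* Let $\mathcal C_\sigma$ consist of the tensors, defined for large $b$, whose components in the frame $(e_a)$ are $O(e^{-\sigma b})$ after applying any word in $\partial_b,X_1,X_2,X_3$. We claim that $h\in\mathcal C_2$.

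We show that $Wh\in C_2$ for every word $W$ in the $X_j$. The induction is first on the number of letters $X_1,X_2$, and then on the length. Removing the first letter of $W$ shows that $Wh\in C_{2-\sqrt2}$.

The equation for $h$ has constant coefficients in the frame $(e_a)$. The field $X_3$ commutes with this frame, and the commutators of $X_1,X_2$ with it are multiples of $e^{-b/\sqrt2}X_3$. Thus $P(Wh)$ is a sum of terms involving earlier words, which lie in $C_2$, and of derivatives of $Wh$ with coefficients in $C_2$. Now (2.3) proves the claim.

*Step 3: vanishing to infinite order.* We no longer keep the harmonic gauge. Suppose that $h\in\mathcal C_\sigma$ with $\sigma\geq2$, and write $\equiv$ for equality modulo $\mathcal C_{\sigma+1/2}$. Quadratic terms and derivatives along $e_1,e_2,e_3$ are then negligible.

For a vector field $\xi=\sum\xi^ae_a\in\mathcal C_\sigma$,
$$(\mathcal L_\xi g_0)_{00}=2\partial_b\xi^0,\qquad (\mathcal L_\xi g_0)_{0j}\equiv\partial_b\xi^j-\lambda_j\xi^j.$$
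We can solve for $\xi$ by integrating from $b=\infty$. After pulling back by its flow, we still have $h\in\mathcal C_\sigma$, and now $h_{0a}\equiv0$.

For each $y\in N$, freeze the tangential components $h_{jl}(b,y)$ in $y$. This defines an $N$-invariant metric, which satisfies (1.4) up to an error that lies, as a function of $(b,y)$, in $\mathcal C_{\sigma+1/2}$. By (1.3) and the nondegeneracy in Lemma 1.3,
$$\mathbb I\equiv\operatorname{diag}(s-x,\ s-x,\ 1/s+x),\qquad\text{where }s^3-s=2x.$$

In the real case $x=0$, and this says that $\partial_bh_{jl}\equiv0$.

In the complex case, the definition of $x$ gives $\partial_bx=x(2\mathbb I(e,e)-\operatorname{tr}\mathbb I)$. Hence
$$\partial_b(x-1/\sqrt2)\equiv\sqrt2\,(x-1/\sqrt2),$$
and integration from infinity gives $x\equiv1/\sqrt2$. So $\mathbb I\equiv\sqrt2$ on the centre and $\mathbb I\equiv1/\sqrt2$ on its orthogonal complement. For $j,l\leq2$ this reads
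$$\partial_bh_{jl}\equiv0,\qquad\partial_bh_{33}\equiv0,\qquad\partial_bh_{j3}\equiv h_{j3}/\sqrt2.$$

None of these equations has a nonzero decaying homogeneous solution, so $h\in\mathcal C_{\sigma+1/2}$. By iteration, for each $m$ there is a diffeomorphism $\varphi_m$, defined for large $b$ and within $O(e^{-2b})$ of the identity, such that $\varphi_m^*g-g_0\in C_m$. In particular $T=\nabla\mathrm{Rm}$ belongs to every $C_m$.

*Step 4: unique continuation.* Since $g$ is Einstein with bounded curvature, $|\Delta T|\leq C|T|$. For large $b$, the Hessian of $b$ is uniformly positive on the level sets and nearly zero in the normal direction. So $b$ is a strongly pseudoconvex weight for $\Delta$. Hörmander's estimate [Hö, Theorem 28.2.3] gives
$$\tau^3\|e^{\tau b}u\|^2+\tau\|e^{\tau b}\nabla u\|^2\leq C\|e^{\tau b}\Delta u\|^2,$$
uniformly for large $\tau$ and for $u$ supported in balls of a fixed small radius.

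Cut off $T$ in a strip $\{b_0\leq b\leq b_0+1\}$, localize to these balls, and take the supremum over the balls. This supremum is finite by Step 3. For large $\tau$, the localization errors and the term $C|T|$ are absorbed. What remains on the right is at most $Ce^{2\tau(b_0+1)}$. Letting $\tau\to\infty$ gives $T=0$ for $b>b_0+1$, and hence everywhere by analyticity.

Thus $g$ is locally isometric to $g_0$. Let $D$ be a developing map.

*Step 5: normalizing $D$.* On the ball $B(p,2)$, the map $D\varphi_{10}$ is within $Ce^{-10b(p)}$ of an isometry $\gamma_p$. Let $p_t$ be the point at height $t$ above $p$. Jacobi fields of $H$ grow at most like $e^{\sqrt2t}$. Therefore $\gamma_{p_t}$ converges, and the limit is within $Ce^{-10b(p)}$ of $\gamma_p$ near $p$.

If $p'$ is close to $p$ on the same horosphere, then $p_t$ and $p'_t$ are joined in their horosphere by $O(e^{\sqrt2t})$ unit steps. Near $p$, the corresponding isometries differ by $O(e^{(2\sqrt2-10)t})$. So the limit is independent of $p$. Composing $D$ with its inverse finishes the proof. ∎

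**Corollary 2.3.** *A complete connected Einstein 4-orbifold that contains such a region isometrically is $H$.*

*Proof.* By analyticity it is locally symmetric, hence of the form $H/\Gamma$, and the embedding is induced by $D$. The image of $D$ contains the exterior of a horoball. That exterior therefore injects into $H/\Gamma$. But the exteriors of any two horoballs meet in a nonempty open set, so $\Gamma$ is trivial. ∎

### 2.4. Uniform collars

Recall that a non-collapsed pointed limit of Einstein 4-manifolds is an Einstein orbifold, and that the convergence is smooth near its regular points [An2, BKN, CN].

**Proposition 2.4.** *For large $i$, there are collars $\Psi_i:Y_{R_0}\to M_i$ with $|\nabla^k(\Psi_i^*g_i-\hat g_i)|\leq C_ke^{-r/4}$, where $R_0$ and $C_k$ are independent of $i$. No bound on $\chi(M_i)$ is needed.*

*Proof.* Let $R_i\geq R_1$ be the least integer for which there is a collar satisfying the hypothesis of Lemma 2.1. Let $\Psi_i$ be the collar given by that lemma. It suffices to show that $R_i$ is bounded. Suppose that $R_i\to\infty$. We construct a collar on $Y_{R_i-1}$ with error less than $\varepsilon$.

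Take any sequence of base points on the level $R_i+4$. By (2.1), Proposition 2.2 and Corollary 2.3, along a subsequence $M_i$ converges smoothly to $H$. Moreover $\Psi_i$ converges to a map $D$ within $Ce^{-2b}$ of the identity. The constant does not depend on the base points.

Fix large numbers $L$ and $t>L+1$. For $R_i-2\leq r\leq R_i+L+1$, put
$$\Theta_i(r,y)=\exp_{\Psi_i(R_i+t,y)}\big(-(R_i+t-r)\,d\Psi_i(\partial_r)\big).$$
In every limit, this map is within $Ce^{-(2-\sqrt2)t}$ of the identity in $C^0$. Smooth it by taking centres of mass with a fixed radial kernel. The same bound then holds in $C^5$.

Interpolate along geodesics between the smoothed map and $\Psi_i$ on $L-1\leq r-R_i\leq L$, and use $\Psi_i$ beyond. This defines a map $\Phi_i'$ on $Y_{R_i-1}$. Choose first $L$ and then $t$ large. Since the base points were arbitrary, for large $i$ the map $\Phi_i'$ is an immersion with $\|\Phi_i'^*g_i-\hat g_i\|_{C^4}<\varepsilon$.

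It remains to check injectivity. Suppose that two points have the same image. One of them has $r\leq R_i+L$, and we take a limit there. If their distance stays bounded, we contradict the fact that the limiting map is uniformly $C^1$-close to the identity.

If their distance tends to infinity, consider the images under $\Psi_i$ of large disjoint neighbourhoods of the two points in $Y_{R_i+3}$. In the limit $H$, each image contains the exterior of a horoball. The images therefore overlap, which contradicts the injectivity of $\Psi_i$.

Thus $\Phi_i'$ is a collar, contrary to the minimality of $R_i$.

Finally, collars of different components are disjoint after a uniform increase of $R_0$. Indeed, the boundary of one collar has bounded diameter and separates its end from the others. It cannot lie deep in another collar, because some vertical ray of that collar would then avoid it. ∎

## 3. Compactness

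### 3.1. Scheme of the proof

Let $K_i=M_i\setminus\Psi_i(\{r>R_0+1\})$. The geometry outside $K_i$ and near $\partial K_i$ is uniformly controlled. For an Einstein metric, the Gauss–Bonnet integrand is a positive multiple of $|\mathrm{Rm}|^2$, which here is bounded below by a positive constant. The bound on $\chi(M_i)$ therefore gives
$$\operatorname{Vol}K_i+\int_{K_i}|\mathrm{Rm}|^2\leq C. \tag{3.1}$$

The essential point is the following lemma, proved in §§3.2–3.5.

**Lemma 3.1.** *The diameters of the $K_i$ are bounded.*

Granting this, the Bishop–Gromov inequality shows that the $M_i$ are uniformly non-collapsed. The next lemma is then essentially due to Fine [Fi2]. We include a short proof.

**Lemma 3.2.** *The curvatures of the $M_i$ are uniformly bounded.*

*Proof.* Otherwise, rescale to $t_i^{-2}g_i$ at a point of maximal curvature $t_i^{-2}$. The limit is a non-flat Ricci-flat ALE manifold [BKN], on which $E$ is flat. Its universal cover is a hyperkähler ALE manifold. By Kronheimer's classification [Kr], it contains a 2-sphere on which the $\mathbb R^3$-valued form $\omega$ has nonzero integral.

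Map this sphere into $M_i$ and pull back $E$. By (1.1), the curvature is $t_i^2(\omega+o(1))$. In a Coulomb gauge on the sphere, the connection form $a_i$ is $O(t_i^2)$. The integral of $da_i$ vanishes, so the integral of the curvature is $O(t_i^4)$. This is a contradiction. ∎

*Proof of the theorem.* The $K_i$ have bounded diameter and bounded geometry. Along a subsequence, the $M_i$ and their collars converge smoothly on compact sets to a self-dual Einstein manifold $(M,g)$ with a collar $\Psi$. By Proposition 2.4 it is a filling of $c$. The comparison diffeomorphisms can be adjusted to equal $\Psi_i\Psi^{-1}$ for large $r$. The uniform decay in Proposition 2.4 then gives uniform convergence on $M$. More precisely,
$$\Psi_i^*g_i-\hat g_i\longrightarrow\Psi^*g-\hat g\quad\text{in }C_\delta\text{ for every }\delta<1/4. \tag{3.2}$$
∎

### 3.2. Collapsed limits

We collect the known results that will be used. Put $v(p)=\operatorname{Vol}B(p,1)$. Let $X$ be a pointed Gromov–Hausdorff limit of $(M_i,p_i)$, and let $\nu$ be the limit of the measures $\mathrm{vol}/v(p_i)$. The space $X$ is unbounded. The measure $\nu$ is locally doubling and has no atoms.

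**(a) Regularity.** Cheeger and Tian [CT, Theorem 0.8] proved that there are universal $\epsilon,C$ such that, for $t\leq1$, the inequality $\int_{B(p,t)}|\mathrm{Rm}|^2\leq\epsilon$ implies $|\mathrm{Rm}|\leq Ct^{-2}$ on $B(p,t/2)$. No lower volume bound is required.

By (3.1), there are therefore sets $\Pi_i\subset M_i$ of bounded cardinality and a constant $\Lambda$ such that $|\mathrm{Rm}|\leq\Lambda$ at distance at least $1$ from $\Pi_i$. Also, the convergence to $X$ has locally bounded curvature outside a finite set $X_{\rm sing}$.

**(b) Local structure** [Fu, CFG]. Outside $X_{\rm sing}$, pull the metrics back by exponential maps. They converge smoothly to a self-dual Einstein metric on a ball, and $X$ is locally the quotient of that ball by a pseudogroup of isometries.

The Killing fields generating this pseudogroup form a locally constant sheaf of nilpotent Lie algebras $\mathfrak n$. Generic orbits have dimension $\dim\mathfrak n\leq3$. If $v(p_i)\to0$, all orbits have positive dimension.

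An invariant tensor on the limit, or an invariant finite set of frames, is approximated smoothly in these charts by objects of the same kind on $M_i$. This is obtained by averaging.

**(c) Dimension one** [Ch]. If a Ricci limit space has a point with unique tangent cone $\mathbb R$, then it is a one-dimensional manifold, possibly with boundary. This applies to $X$ as soon as $\dim\mathfrak n=3$ somewhere.

**(d) Mass transport** [AL]. Consider finite graphs of bounded degree, with marks in a compact metric space, rooted at a uniformly chosen vertex. A subsequence converges in law in the local topology. The limit, with root $o$, satisfies
$$\mathbb E\sum_qF(o,q)=\mathbb E\sum_qF(q,o)$$
for every bounded Borel function $F$ of the marked graph and two adjacent vertices.

### 3.3. Existence of a neck

Assume from now on that $\operatorname{diam}K_i\to\infty$.

**Lemma 3.3.** *Some pointed limit of the $M_i$ is one-dimensional.*

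*Proof.* Fix $\rho>0$, small in terms of $\Lambda$. Choose a maximal $\rho$-separated subset of $K_i$, and join points at distance at most $10\rho$. These graphs have bounded degree, and their cardinalities tend to infinity.

Mark each vertex $p$ with $v(p)$ and with the metric pulled back to a ball of radius $100\rho$ by the exponential map, in some orthonormal frame. Mark each vertex and edge also with the closed set of pairs of frames in the corresponding charts that are identified in $M_i$. Near $\Pi_i$, use a dummy mark. By (a), the marks lie in a compact space.

Choose the root uniformly and pass to a limit in law. For fixed $L$, only boundedly many vertices lie within distance $L$ of $\Pi_i\cup\partial K_i$. For fixed $t>0$, only boundedly many have $v\geq t$, by (3.1). So almost every limit graph describes a collapsed pointed limit $X$ with $X_{\rm sing}=\emptyset$. The marks determine $X$, its charts and $\mathfrak n$.

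Suppose that $\dim\mathfrak n\leq2$ with positive probability. On this event, Lemmas 1.1 and 1.2 give a vector field $V$ on all of $X$, since their constructions depend only on the metric and on $\mathfrak n$. For every nonzero, nonnegative, compactly supported Lipschitz function $\phi$,
$$-\int_X\langle\nabla\phi,V\rangle>0. \tag{3.3}$$
Here we integrate against the Riemannian measure of the orbit space, not against $\nu$. By Lemma 1.2, neither the boundary nor the isolated singularities contribute to the integration by parts.

We claim that $\int_{B(p,2\rho)}|V|\leq C(\Lambda)$.

If $\dim\mathfrak n=2$, Lemma 1.2 gives $\int\phi^2|V|^2\leq144\int|\nabla\phi|^2$. Balls in $X$ have bounded area, since its curvature is bounded below. This gives the claim.

If $\dim\mathfrak n=1$, work in the chart at $p$. The function $z$ is positive and superharmonic, so $\int|\nabla\log z|^2\leq C$ on the ball of radius $10\rho$. Every orbit meeting the ball of radius $2\rho$ must leave this larger ball, since otherwise its circumcentre would be a zero of $K$. Such orbits thus have length at least $8\rho$ in the larger ball. The coarea formula gives the claim.

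Let $(\phi_p)$ be the partition of unity obtained by normalizing a fixed cutoff of the distances to the vertices, with $\phi_p$ supported in $B(p,2\rho)$. Put
$$F(p,q)=\int_X\langle\phi_p\nabla\phi_q-\phi_q\nabla\phi_p,\,V\rangle,$$
and put $F=0$ when $\dim\mathfrak n=3$. This is a bounded, antisymmetric Borel function of the marked graph. By (d), $\mathbb E\sum_qF(o,q)=0$. But when $\dim\mathfrak n\leq2$, (3.3) gives
$$\sum_qF(o,q)=-\int_X\langle\nabla\phi_o,V\rangle>0.$$
This contradiction shows that $\dim\mathfrak n=3$ almost surely. ∎

### 3.4. The Chern–Simons invariant of a neck

In the next lemma the set $X_{\rm sing}$ may be nonempty.

**Lemma 3.4.** *Every one-dimensional limit $X$ is a line. For a suitable coordinate $r$ on it, $s>0$ outside $X_{\rm sing}$ and $\nu((-\infty,0])<\infty$.*

*Proof.* The space $X$ is a line or a half-line, with coordinate $r$. At interior points outside $X_{\rm sing}$, the local models are those of §1.4. Approximating $r$ on $M_i$ gives closed separating hypersurfaces $\Sigma_i(r)$, whose diameters tend to zero. We have $\nu=\sigma\,dr$, where
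$$\sigma(r)=\lim\operatorname{Vol}\Sigma_i(r)/v(p_i)>0.$$

The isotropy of the limiting pseudogroup along such an orbit is finite. So an $\mathfrak n$-invariant frame of $E$ has finitely many images under the pseudogroup. By (b), there is a cover of $\Sigma_i(r)$, of bounded degree, on which $E$ has a trivialization converging to an invariant one. By Lemma 1.3, the Chern–Simons density in this trivialization is $s+1/s+o(1)$.

Let $\Omega_i$ be the compact region between $\Sigma_i(r_1)$ and $\Sigma_i(r_2)$. The Pontryagin form of $E$ is exactly $6\,\mathrm{vol}$, however large the curvature of $M_i$ is in $\Omega_i$. Hence
$$6\operatorname{Vol}\Omega_i=\Big[\big(s+1/s+o(1)\big)\operatorname{Vol}\Sigma_i(r)\Big]_{r_1}^{r_2}\quad\bmod\ \frac{4\pi^2}{m}\mathbb Z,$$
where $m$ is a fixed common multiple of the covering degrees. Both sides tend to zero, so for large $i$ they are equal as real numbers.

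Divide by $v(p_i)$ and put $\beta=\frac16(s+1/s)\sigma$. We obtain
$$\beta(r_2)-\beta(r_1)=\nu([r_1,r_2]).$$
Since $\nu$ has no atoms, $\beta$ extends to a locally absolutely continuous function on all of $X$. Since $|s+1/s|\geq2$, it satisfies
$$0<\beta'=\sigma\leq3|\beta|\quad\text{almost everywhere}.$$
By Gronwall's lemma, $\beta$ never vanishes.

If $X$ had an endpoint, the same computation for the compact region bounded by a single $\Sigma_i(r)$ would give $\beta=0$ at that endpoint. So $X=\mathbb R$. Orient it so that $\beta>0$. Then $s>0$ and $\nu((-\infty,0])\leq\beta(0)$. ∎

### 3.5. Proof of Lemma 3.1

For $p\in M_i$, let $w(p)$ be the infimum of the radii $t<1/4$ for which some two points at distance $1/2$ from $p$ cannot be joined in $B(p,1)\setminus\bar B(p,t)$. Put $w(p)=1/4$ if there is no such radius.

Suppose that $p_i$ converges to a point outside $X_{\rm sing}$. If $X$ is a line, the hypersurfaces $\Sigma_i$ show that $w(p_i)\to0$. Conversely, if $\dim\mathfrak n\leq2$ at the limit point, then the orbit through it has codimension at least two and does not separate locally. So $w(p_i)\not\to0$. By (c) and Lemma 3.4, $w(p_i)\to0$ therefore forces $X$ to be a line.

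We first move away from the points of large curvature. Pass to a subsequence so that $\Pi_i$ consists of finitely many sequences, each with a pointed limit. Consider those whose limit is a line, together with the sequence given by Lemma 3.3. After a further subsequence, one of them, say $q_i$, has the least value of $v$.

In the limit based at $q_i$, the measure of a unit ball tends to zero as $r\to-\infty$. A diagonal argument gives points $q_i'$ with
$$\operatorname{dist}(q_i',\Pi_i)\geq2,\qquad w(q_i')\to0,\qquad v(q_i')/v(q_i)\to0.$$
Put
$$\mathcal T_i=\{p:\ \operatorname{dist}(p,\Pi_i)\geq2,\ \ w(p)\leq w(q_i'),\ \ v(p)\leq v(q_i')\}.$$
For each $i$, the function $v$ has a positive lower bound on $M_i$. Choose $p_i\in\mathcal T_i$ with $v(p_i)\leq2\inf_{\mathcal T_i}v$.

The limit $X$ based at $p_i$ is a line. Moreover $\operatorname{dist}(p_i,\Pi_i)\to\infty$. Otherwise one of the sequences in $\Pi_i$ would have a line as its limit and, by Bishop–Gromov, would have $v=o(v(q_i))$. This contradicts the choice of $q_i$.

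Thus $X_{\rm sing}$ is empty, and $s>0$ is defined on all of $\mathbb R$. By Lemma 1.3, $\mathbb I>0$. The flow of $-(2+\tanh r)\partial_r$ therefore strictly contracts every tangent vector of the local models, and it moves points towards $r=-\infty$.

Approximate this vector field on $M_i$. Let $\varphi_i$ be its flow for a fixed large time, and put $p_i'=\varphi_i(p_i)$. For large $i$ we have $\operatorname{dist}(p_i',\Pi_i)\geq2$ and, by Lemma 3.4, $v(p_i')<\frac12v(p_i)$.

We also have $w(p_i')\leq w(p_i)$. Indeed, in a thin neck a small ball separates in the sense defining $w$ exactly when it meets every path crossing the neck from one side to the other. The diffeomorphism $\varphi_i$ preserves this property, and it maps $\bar B(p_i,t)$ into $\bar B(p_i',t)$.

So $p_i'\in\mathcal T_i$ and $v(p_i')<\inf_{\mathcal T_i}v$, a contradiction. This proves Lemma 3.1, and with it the theorem. ∎

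### 3.6. Proof of the corollary

(1) Closedness follows at once from the theorem. Infinitely many distinct fillings of one structure, with bounded Euler characteristic, would have a subsequence converging in the sense of (3.2). This contradicts the local uniqueness in (C).

(2) Here analyticity means that the tensors defining $c_t$ depend analytically on $t$ in each $C^k$, with a fixed contact structure in the CR case. Let $T_M$ be the set of parameters in question. It is closed by (1).

Fix $t_0\in T_M$, and let $g^1,\dots,g^m$ be the self-dual Einstein fillings of $c_{t_0}$ on $M$. By (C) and the analytic implicit function theorem, they extend to analytic families $g^j_t$ of Einstein fillings. By the theorem, (3.2) and local uniqueness, every self-dual Einstein filling of $c_t$ on $M$ is one of the $g_t^j$ when $t$ is close to $t_0$.

Fix a small ball $B\subset M$. An Einstein metric that is self-dual on $B$ is self-dual everywhere. So, near $t_0$, the set $T_M$ is the zero set of the analytic function
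$$t\longmapsto\prod_j\int_B|W^-(g_t^j)|^2.$$

(3) Let $c_i$ converge to the standard structure, and let $M_i$ be arbitrary self-dual Einstein fillings. By Proposition 2.4, their limit based in the collars is an Einstein orbifold. It contains the exterior of a ball of $H$, with a self-dual Einstein metric exponentially asymptotic to $g_0$.

Restrict to the exterior of a large horoball containing that ball, and pass to harmonic gauge as in §2.2. Corollary 2.3 shows that the limit is $H$. The convergence is then smooth, and $K_i$ converges to a compact region of $H$. So $M_i$ is diffeomorphic to $H$ for large $i$, and $g_i\to g_0$ in the sense of the theorem. ∎
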